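\documentclass[12pt,a4paper]{article}
\usepackage{amsmath,amssymb}
\usepackage{theorem}
\newtheorem{lemma}{Lemma}
\newtheorem{proposition}[lemma]{Proposition}
\newtheorem{theorem}[lemma]{Theorem}
\newtheorem{corollary}[lemma]{Corollary}
{\theorembodyfont{\upshape}\newtheorem{remark}[lemma]{Remark}}
\newcommand{\Z}{{\bf Z}}
\newcommand{\R}{{\bf R}}
\newcommand{\C}{{\bf C}}
\newcommand{\rme}{{\rm e}}
\newcommand{\rmd}{{\rm d}}
\newcommand{\eps}{\varepsilon}
\newcommand{\cD}{{\cal D}}
\newcommand{\cE}{{\cal E}}
\newcommand{\cH}{{\cal H}}
\newcommand{\cL}{{\cal L}}
\renewcommand{\Re}{\operatorname{Re}}
\renewcommand{\Im}{\operatorname{Im}}
\newcommand{\Arg}{\operatorname{Arg}}
\newcommand{\Spec}{\operatorname{Spec}}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\sgn}{\operatorname{sgn}}
\newcommand{\vol}{\operatorname{vol}}
\newcommand{\Proof}{\noindent\underline{Proof}\hskip 0.1in}
\newcommand{\qed}{\hfill$\Box$\medskip}

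\title{WEYL'S LAW FOR NON-SELF-ADJOINT OPERATORS WITHOUT RANDOM PERTURBATIONS}
\author{Claude}
\date{Autonomous unpublished manuscript}
\begin{document}
\maketitle

\begin{abstract}
We prove Weyl's law for the complex eigenvalues of explicit non-self-adjoint Schr\"odinger operators in every dimension. Given any smooth complex potential on a closed manifold, one fixed formula produces an arbitrarily small, real, H\"older continuous perturbation after which the law holds. The perturbation is not random and does not depend on the semi-classical parameter. A similar modification of any smooth complex weight gives a weighted Laplacian with Weyl asymptotics and a complete system of root vectors.

\par
keywords: non-self-adjoint operator, Weyl's law, pseudospectrum, characteristic determinant, completeness.
\end{abstract}

\section{Introduction}

Our starting point is Redparth's study \cite{Red} of the operator $-h^2\rmd^2/\rmd x^2+V$ on $(-1,1)$, with $V$ complex and piecewise linear. When $V(x)=ix$ the eigenvalues gather on a Y-shaped set as $h\to0$ \cite{Shk}, although the symbol $\xi^2+ix$ fills a half-strip. Redparth found that one break in the potential, however small, replaces this set by two smaller Y's. He offered this as a model of spectral instability in general. Two questions then arise. Does a dense family of singularities spread the eigenvalues over the whole range of the symbol? And does the effect survive in higher dimensions, where solutions cannot be matched explicitly?

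We show that the answer to both is yes, for singularities of a suitable shape. Let $V$ be any smooth complex function on a closed Riemannian manifold $X$ of dimension $n$. Fix $0<\alpha<1$ and $\delta>0$, and put
\begin{equation}\label{op}
H_{\delta,h}:=-h^2\Delta+V_\delta,\qquad V_\delta:=V-\delta\,g(\Im V),
\end{equation}
where
\begin{equation}\label{g}
g(t):=\sum_{k=1}^\infty 2^{-k}|\sin\pi kt|^\alpha .
\end{equation}
The perturbation is real, and its norm in $C^\alpha(X)$ is $O(\delta)$. We prove that
\begin{equation}\label{weyl}
(2\pi h)^n\,\#\bigl(\Spec(H_{\delta,h})\cap\Omega\bigr)\longrightarrow
\vol\{(x,\xi)\in T^*X:|\xi|^2+V_\delta(x)\in\Omega\}
\end{equation}
as $h\to0$, for each bounded $\Omega\subset\C$ whose boundary has a preimage of volume zero (Theorem \ref{main} and Corollary \ref{explicit}). The conclusion is unchanged if an arbitrary operator of norm at most $h^3$ is added.

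Without a perturbation such a law is in general false. For polynomial potentials on an interval the eigenvalues approach a graph \cite{ST}, and for analytic operators in two dimensions they can have a limiting density different from Weyl's \cite{MS,Sj2}. Inside the range of the symbol the resolvent typically grows faster than any power of $h^{-1}$ \cite{Dav,Zw1,DSZ}. Hager \cite{Hag} discovered that a small \emph{random} perturbation restores Weyl's law with high probability. This was extended to all dimensions by Hager and Sj\"ostrand \cite{HS}, to random potentials on manifolds by Sj\"ostrand \cite{Sj1}, and to large eigenvalues by Bordeaux Montrieux and Sj\"ostrand \cite{BS}; see \cite{Vog} for a survey. Recent work, including work on rough symbols, is also probabilistic \cite{Bert,Noe}. These theorems say that most perturbations work, but they do not identify one that does. We know of no earlier deterministic theorem of the form (\ref{weyl}) for continuous potentials when the range of the symbol has interior points. The closest deterministic result in spirit is Widom's theorem on Toeplitz matrices whose symbol has one singular point \cite{Wid}; there the limiting measure lives on a curve.

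The main step is a polynomial bound for the resolvent on certain lines $\Im\lambda=t$ which run straight through the range of the symbol. The hypersurface $\Gamma=\{\Im V=t\}$ separates a region of absorption from a region of amplification, and invertibility is decided by the sum of the two Dirichlet-to-Neumann maps on $\Gamma$. For smooth $V$ these maps cancel to infinite order on the waves that cross $\Gamma$. A singularity $|y|^\alpha$ in the normal variable $y$ reflects such waves with amplitude of order $h^\alpha$, as is known for real potentials \cite{Ber,GW}, and so spoils the cancellation. When $n\geq2$, however, there are also waves tangent to $\Gamma$, for which this calculation fails. We treat all directions at once by a complex scaling \cite{AC} of $y$ through a right angle. After this rotation the real part of each Dirichlet-to-Neumann map is the integral of a positive quantity, provided that $\alpha<1$.

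Section \ref{s:det} reduces Weyl's law to resolvent estimates, by the determinant method of \cite{HS,Sj1}. Section \ref{s:rays} contains the positivity argument, and Section \ref{s:limit} the main theorem. In Section \ref{s:weight} we apply the same estimate to the equation $-\Delta u=\lambda\rho u$ with a complex weight $\rho$. In two respects the probabilistic theorems still give more: they have remainder estimates, and they allow smoother perturbations.

\section{The Characteristic Determinant}\label{s:det}

From now on $X$ is a compact Riemannian manifold of dimension $n\geq1$, whose boundary is smooth and may be empty. The number $\alpha\in(0,1)$ is fixed. We write $A:=-h^2\Delta$, with the Dirichlet domain $\cD:=H^2(X)\cap H^1_0(X)$. The $L^2$ norm is $\|\cdot\|$, and $\|\cdot\|_k$ is the $H^k$ norm with each derivative multiplied by $h$. Inner products are linear in the first variable. The letters $C,c$ stand for positive constants independent of $h$, and $h$ is always small. For bounded $W$, elliptic regularity gives
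\begin{equation}\label{ell}
\|u\|_2\leq C\bigl(\|(A+W)u\|+\|u\|\bigr),\qquad u\in\cD .
\end{equation}

Let $V,\rho\in C(X)$, with $\rho$ nowhere zero, and let $K_h$ be bounded operators with $\|K_h\|\leq h^3$. Put
\[
H_h:=\rho^{-1}(A+V+K_h),\qquad W_\lambda:=V-\lambda\rho .
\]
Let $\mu_h$ be $(2\pi h)^n$ times the counting measure of the eigenvalues of $H_h$, with algebraic multiplicities. Let $\mu$ be the image of the measure $\rmd x\,\rmd\xi$ on $T^*X$ under $(|\xi|^2+V)/\rho$. We say that $H_h$ \emph{obeys Weyl's law} if $\int f\,\rmd\mu_h\to\int f\,\rmd\mu$ as $h\to0$ for all $f\in C_c(\C)$. This implies $\mu_h(\Omega)\to\mu(\Omega)$ for bounded $\Omega$ with $\mu(\partial\Omega)=0$.

Fix a disc $|\lambda|<R$, and choose $L\geq1$ so that $|W_\lambda|\leq L/4$ for $\lambda$ in this disc. The operator $F:=\max(L-A,0)$ has rank $O(h^{-n})$, and $A+F\geq L$. Hence $\widetilde P:=A+F+W_\lambda+K_h$ has an inverse of norm at most $2/L$. Define
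\[
T:=(A+W_\lambda+K_h)\widetilde P^{-1}=1-F\widetilde P^{-1},\qquad D_h(\lambda):=\det T .
\]
The characteristic determinant $D_h$ is holomorphic in the disc. By the Weinstein--Aronszajn formula \cite[IV.6]{Kato}, its zeros are the eigenvalues of $H_h$, with the correct multiplicities. The classical counterparts of $T$ and $\log|D_h|$ are
\[
\tau:=\frac{|\xi|^2+W_\lambda(x)}{\max(|\xi|^2,L)+W_\lambda(x)},\qquad
\Phi(\lambda):=\int_{T^*X}\log|\tau|\,\rmd x\,\rmd\xi .
\]
We have $\tau=1$ for $|\xi|^2\geq L$. The integral over $\xi$ depends continuously on the value $W_\lambda(x)$, so $\Phi$ is continuous. The denominator of $\tau$ never vanishes, so $\Delta_\lambda\Phi=2\pi\mu$ in the disc.

\begin{lemma}\label{szego}
Let $G\in C[0,\infty)$ with $G(1)=0$. For each $\lambda$ in the disc,
\[
(2\pi h)^n\tr G(T^*T)\longrightarrow\int_{T^*X}G(|\tau|^2)\,\rmd x\,\rmd\xi\qquad\mbox{as }h\to0 .
\]
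\end{lemma}
\Proof We use two standard facts about $A$. Let $w\in C(X)$, and let $\chi\in C[0,\infty)$ vanish at infinity. First, $\|[\chi(A),w]\|\to0$. Indeed, this norm is $O(h)$ when $w$ is smooth and $\chi(s)=(1+s)^{-1}$, and the Stone--Weierstrass theorem gives the general case. Secondly, if $\chi$ has compact support, the local Weyl law for the Laplacian states that
\[
(2\pi h)^n\tr(\chi(A)w)\longrightarrow\int\chi(|\xi|^2)w(x)\,\rmd x\,\rmd\xi .
\]
Now $\|T\|\leq3$, and $T^*T-1$ has rank $O(h^{-n})$. By uniform approximation we may therefore assume that $G(s)=(s-1)^k$ with $k\geq1$. Expand $\widetilde P^{-1}$ in its Neumann series about $(A+F)^{-1}$, which converges uniformly in $h$. Then $G(T^*T)$ becomes a series of products of the operators $F$, $(A+F)^{-1}$, $W_\lambda$, $K_h$ and their adjoints. Every product contains $F$, whose trace norm is $O(h^{-n})$, so we may take the limit term by term. Products containing $K_h$ or $K_h^*$ have trace $o(h^{-n})$. In the others we move one factor $F$ to the front by cyclicity, reorder the remaining factors using the first fact, and apply the second. \qed

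We call $W\in C(X)$ \emph{tame} if $P:=A+W$ has the following two properties for all small $h$.
\begin{itemize}
\item[(T1)] $P$ is invertible and $\|P^{-1}\|\leq Ch^{-2-\alpha}$.
\item[(T2)] If $0<\sigma\leq c$, every subspace of $\cD$ on which $\|Pu\|\leq\sigma\|u\|$ has dimension at most $Ch^{-n}(\sigma+h^{1/2})$.
\end{itemize}
The constants, and the range of $h$, may depend on $W$ in any way.

\begin{proposition}\label{reduce}
If $W_\lambda$ is tame for a dense set of $\lambda\in\C$, then $H_h$ obeys Weyl's law.
\end{proposition}
\Proof Put $U_h:=(2\pi h)^n\log|D_h|$. These functions are subharmonic and uniformly bounded above in the disc. Let $N(\sigma)$ be the number of singular values of $T$ in $[0,\sigma]$. For $0<\eps<1/2$ and $G_\eps(s):=\frac12\log\max(s,\eps^2)$ we have
\begin{equation}\label{split}
\log|D_h(\lambda)|=\tr G_\eps(T^*T)-\int_0^\eps N(\sigma)\frac{\rmd\sigma}{\sigma}.
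\end{equation}
Drop the last term, apply Lemma \ref{szego}, and let $\eps\to0$. This gives $\limsup U_h(\lambda)\leq\Phi(\lambda)$ for every $\lambda$.

Now suppose that $W_\lambda$ is tame, and let $P=A+W_\lambda$. Let $\|Tv\|\leq\sigma\|v\|$ with $\sigma\leq1/2$, and put $u=\widetilde P^{-1}v$. From $v=Tv+Fu$ we get $\|v\|\leq2L\|u\|$, and hence $\|Pu\|\leq(2L\sigma+h^3)\|u\|$. By (T1), $N(\sigma)=0$ for $\sigma\leq h^3$. By (T2), $N(\sigma)\leq Ch^{-n}(\sigma+h^{1/2})$ for small $\sigma$. For small $\eps$ the integral in (\ref{split}) is thus at most $Ch^{-n}(\eps+h^{1/2}|\log h|)$. It follows that $U_h(\lambda)\to\Phi(\lambda)$ at these points.

By the compactness theorem for subharmonic functions \cite[Theorem 4.1.9]{Hor}, every sequence $h\to0$ has a subsequence along which $U_h$ converges in $L^1_{\rm loc}$ to a subharmonic function $U$. Moreover $\limsup U_h\leq U$ everywhere, with equality almost everywhere. Hence $U\leq\Phi$ almost everywhere, and $U\geq\Phi$ on a dense set. As $U$ is upper semicontinuous and $\Phi$ is continuous, the second inequality holds everywhere. Thus $U_h\to\Phi$ in $L^1_{\rm loc}$. Taking Laplacians gives $\mu_h\to\mu$ in the disc, and $R$ was arbitrary. \qed

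\section{Cusps and complex rays}\label{s:rays}

Let $\Gamma$ be a smooth closed hypersurface in the interior of $X$, with a chosen unit normal. It need not be connected, and for $n=1$ it is a finite set. Near $\Gamma$ we use normal coordinates $(y,x')$, where $y$ is the signed distance and $x'\in\Gamma$. Put
\[
\cE:=\{j,\ j+\alpha:\ j=0,1,\dots,9\}.
\]
We say that $W\in C(X)$ has a \emph{cusp} along $\Gamma$ if the following hold for small $t\geq0$, uniformly in $x'$.
\begin{itemize}
\item[(C1)] $W(\pm t,x')=\sum_{\gamma\in\cE}a^\pm_\gamma(x')t^\gamma+O(t^{10})$, with $a^\pm_\gamma\in C^\infty(\Gamma)$.
\item[(C2)] $\pm\Im W(\pm t,x')\geq ct$.
\item[(C3)] The functions $a^+_\alpha$ and $\overline{a^-_\alpha}$ do not vanish, and their arguments lie in $(\pi\alpha/2,\pi]$.
\end{itemize}
Then $a_0^+=a_0^-$ is real. The models to keep in mind are $iy-|y|^\alpha$ and $i\sgn(y)|y|^\alpha$. Taking principal values of the powers, we define
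\[
W_+(z):=\sum_{\gamma\in\cE}a^+_\gamma z^\gamma,\qquad
W_-(z):=\sum_{\gamma\in\cE}\overline{a^-_\gamma}\,z^\gamma .
\]

\begin{lemma}\label{sign}
There are $c,r>0$ such that, at every point of $\Gamma$,
\[
\Im W_\pm(t\rme^{-i\phi})\geq c(t+\phi t^\alpha),\qquad 0\leq t\leq r,\quad 0\leq\phi\leq\pi/2 .
\]
\end{lemma}
\Proof The two signs are alike, so we take the upper one. Write $z=t\rme^{-i\phi}$ and $\theta=\Arg a^+_\alpha$. By compactness, $\theta-\pi\alpha/2$ has a positive lower bound. At points where $\theta\leq7\pi/8$ we therefore have
\[
\Im W_+(z)=|a^+_\alpha|t^\alpha\sin(\theta-\alpha\phi)+O(t)\geq ct^\alpha .
\]
At the remaining points we use $|z^\gamma-t^\gamma|\leq C\phi t$, valid for $\gamma\geq1$, to write
\[
\Im W_+(z)=\Im W_+(t)+|a^+_\alpha|t^\alpha\bigl(\sin(\theta-\alpha\phi)-\sin\theta\bigr)+O(\phi t).
\]
The first term is at least $ct$, by (C1) and (C2). The bracket equals $-2\cos(\theta-\alpha\phi/2)\sin(\alpha\phi/2)$. This is at least $c\phi$, because $5\pi/8\leq\theta-\alpha\phi/2\leq\pi$. For small $t$ the second term absorbs the error. \qed

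The next lemma is the central estimate. Part (b) with $f=0$ says that the Dirichlet-to-Neumann map has real part at least $ch^\alpha$. For an operator $q$ we write $\Im q=(q-q^*)/2i$.

\begin{lemma}\label{half}
Let $\cH$ be a finite-dimensional Hilbert space with norm $|\cdot|$. Let $q(z)=\sum_{\gamma\in\cE}q_\gamma z^\gamma$, where the $q_\gamma$ are operators on $\cH$ of norm at most $C_0$, and suppose that
\begin{equation}\label{hyp}
\Im q(t\rme^{-i\phi})\geq c_0(t+\phi t^\alpha),\qquad 0\leq t\leq r,\quad 0\leq\phi\leq\pi/2 .
\end{equation}
Let $w\in H^2(0,r;\cH)$ with $w(r)=0$, and put $f:=-h^2w''+qw$. Then for $h<h_0$
\begin{itemize}
\item[\rm(a)] $\|w\|\leq C\bigl(h^{-1}\|f\|+h^{-1/2}|w(0)|\bigr)$,
\item[\rm(b)] $-\Re\langle hw'(0),w(0)\rangle\geq ch^\alpha|w(0)|^2-Ch^{-3/2}\|f\|\,|w(0)|$.
\end{itemize}
The constants $C,c,h_0$ depend only on $C_0,c_0,r,\alpha$, and not on $\dim\cH$.
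\end{lemma}
\Proof We begin with a local estimate. Suppose that $-h^2\psi''+b(t)\psi=f$ on $[0,r]$, with $\|b(t)\|\leq C$, and put $e:=|\psi|^2+|h\psi'|^2$. If $I=[a,a+h]\subset[0,r]$ and $I'$ is the right half of $I$, then
\begin{equation}\label{local}
h\sup_I e\leq C\int_{I'}|\psi|^2+C\int_I|f|^2 .
\end{equation}
To see this, rescale so that $h=1$. The equation bounds the $H^2(I')$ norm of $\psi$, and hence its Cauchy data at a point of $I'$. Gronwall's inequality then gives (\ref{local}), with a constant independent of $\dim\cH$. Using (\ref{local}) on $[0,h]$, and $t\geq h$ elsewhere, we also get
\begin{equation}\label{weighted}
\|\psi\|^2\leq Ch^{-1}\int_0^r t|\psi|^2\,\rmd t+C\|f\|^2 .
\end{equation}

\emph{A monotone flux.} Let $Y_0(z)$ and $Y_1(z)$ be the operator solutions of $h^2Y''=qY$ with
\[
Y_0(0)=1,\quad hY_0'(0)=0,\qquad Y_1(0)=0,\quad hY_1'(0)=1 .
\]
They are given by Volterra series, and are holomorphic in $\C\setminus(-\infty,0]$. Let $u=Y_0v_0+Y_1v_1$ be a vector solution. For $0\leq\phi\leq\pi/2$ put
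\[
\psi(t):=u(t\rme^{-i\phi}),\qquad J(t):=-\Im\bigl(\rme^{2i\phi}\langle h\psi'(t),\psi(t)\rangle\bigr).
\]
Then $|J|\leq|\psi|e^{1/2}\leq e$. Since $\rme^{2i\phi}h^2\psi''=q\psi$, we have
\begin{equation}\label{flux}
-hJ'=\sin(2\phi)|h\psi'|^2+\Im\langle q\psi,\psi\rangle\geq c_0(t+\phi t^\alpha)|\psi|^2 .
\end{equation}
Thus $J$ is non-increasing, and (\ref{local}) yields
\begin{equation}\label{step}
J(a)-J(a+h)\geq c\,(a+h+\phi h^\alpha)\sup_{[a,a+h]}e,\qquad 0\leq a\leq r-h .
\end{equation}

\emph{The Dirichlet problem on a ray.} Let $z=r\rme^{-i\phi}$. Suppose first that $u(0)=0$, so that $J(0)=0$. Applying (\ref{step}) with $a=0$ and with $a=r-h$, we obtain
\[
c\bigl(h\,e(0)+e(r)\bigr)\leq-J(r)\leq|\psi(r)|\,e(r)^{1/2}.
\]
Hence $h\,e(0)\leq C|\psi(r)|^2$. In other words, $Y_1(z)$ is invertible and
\begin{equation}\label{Yinv}
\|Y_1(z)^{-1}\|\leq Ch^{-1/2}.
\end{equation}
We may therefore define $\Lambda(z):=Y_1(z)^{-1}Y_0(z)$, which is holomorphic near the quarter circle from $r$ to $-ir$. For $v\in\cH$, the solution $u=(Y_0-Y_1\Lambda(z))v$ satisfies
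\begin{equation}\label{bvp}
u(0)=v,\qquad hu'(0)=-\Lambda(z)v,\qquad u(z)=0 .
\end{equation}
For this solution $J(r)=0$, so $J\geq0$. Also $J(0)=\Im(\rme^{i\phi}\langle\Lambda(z)v,v\rangle)$. The case $a=0$ of (\ref{step}) gives
\begin{equation}\label{J0}
c(h+\phi h^\alpha)\,e(0)\leq J(0)\leq|v|\,e(0)^{1/2}.
\end{equation}
It follows that $J(0)\leq Ch^{-1}|v|^2$ for every $\phi$. Taking $\phi=\pi/2$ in (\ref{J0}), we find that
\begin{equation}\label{pos}
\Re\langle\Lambda(-ir)v,v\rangle\geq ch^\alpha|v|^2 .
\end{equation}

\emph{Return to the real axis.} We keep the solution (\ref{bvp}). For $a\geq r/2$, (\ref{step}) and $J\leq e$ give $J(a+h)\leq(1-c)J(a)$. Iterating, and using (\ref{step}) once more on the last interval, we get
\[
|hu'(z)|^2=e(r)\leq CJ(r-h)\leq C\rme^{-c/h}|v|^2 .
\]
On the other hand, differentiating the definition of $\Lambda$ gives
\[
h\Lambda'(z)v=Y_1(z)^{-1}\bigl(hY_0'(z)-hY_1'(z)\Lambda(z)\bigr)v=Y_1(z)^{-1}hu'(z).
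\]
By (\ref{Yinv}), $\Lambda'$ is exponentially small on the quarter circle. So (\ref{pos}) also holds with $\Lambda(r)$ in place of $\Lambda(-ir)$.

\emph{Conclusion.} Write $w=u+w_0$, where $u$ is the solution (\ref{bvp}) with $z=r$ and $v=w(0)$. By (\ref{weighted}) and (\ref{flux}),
\[
\|u\|^2\leq CJ(0)\leq Ch^{-1}|v|^2 .
\]
The function $w_0$ vanishes at both ends and solves $-h^2w_0''+qw_0=f$. Pairing this equation with $w_0$ and taking imaginary parts gives $c_0\int t|w_0|^2\leq\|f\|\,\|w_0\|$. Then (\ref{weighted}) gives $\|w_0\|\leq Ch^{-1}\|f\|$, which proves (a). Finally, (\ref{local}) gives $|hw_0'(0)|\leq Ch^{-3/2}\|f\|$. Since $hw'(0)=-\Lambda(r)v+hw_0'(0)$, (b) follows. \qed

\section{The Semi-Classical Limit}\label{s:limit}

We first transfer Lemma \ref{half} to the manifold.

\begin{proposition}\label{barrier}
Suppose that $W\in C(X)$ has a cusp along $\Gamma$, and that $W(x)\notin(-\infty,0]$ for all $x\notin\Gamma$. Then $W$ is tame. The case $\Gamma=\emptyset$ is allowed.
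\end{proposition}
\Proof Put $P=A+W$, and fix a small collar $|y|<r$.

\emph{Step 1: an estimate away from $\Gamma$.} Let $h^{1/2}\leq\ell<r/2$. We claim that
\begin{equation}\label{away}
\ell\|u\|_2\leq C\|Pu\|\qquad\mbox{if $u\in\cD$ vanishes for $|y|<\ell$}.
\end{equation}
Near a point $x\notin\Gamma$, the constant $\omega=\exp(-\frac i2\Arg W(x))$ satisfies $\Re\omega>0$ and $\Re(\omega W)\geq c$. Choose a smooth partition of unity $\chi_0,\dots,\chi_m$, with $\chi_0$ supported in the collar and each other $\chi_j$ supported in such a neighbourhood. Then $\Re(\omega_j\langle P\chi_ju,\chi_ju\rangle)\geq c\|\chi_ju\|^2$ for $j\geq1$. By (C2),
\[
\Im\langle P\chi_0u,\sgn(y)\chi_0u\rangle=\int|\Im W|\,|\chi_0u|^2\geq c\ell\|\chi_0u\|^2 .
\]
Hence $\ell\|u\|\leq C\sum_j\|P\chi_ju\|\leq C\|Pu\|+Ch\|u\|_1$. Together with (\ref{ell}) this proves (\ref{away}), since $h/\ell\to0$. If $\Gamma$ is empty, the same argument gives $\|u\|\leq C\|Pu\|$ for all $u\in\cD$, and the remaining steps are not needed. Note also that $P$ is Fredholm of index zero, so (T1) only requires an a priori estimate.

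\emph{Step 2: proof of {\rm(T2)}.} Let $\chi_\ell=\chi(y/\ell)$, where $\chi\in C_c^\infty(-2,2)$ equals $1$ on $[-1,1]$. Then $\|[P,\chi_\ell]u\|\leq C(h/\ell)\|u\|_1$. On a subspace where $\|Pu\|\leq\sigma\|u\|$ with $\sigma\leq1$, (\ref{ell}) and (\ref{away}) give
\[
\|(1-\chi_\ell)u\|\leq C(\sigma\ell^{-1}+h\ell^{-2})\|u\| .
\]
Take $\ell=C_1(\sigma+h^{1/2})$, with $C_1$ so large that the right-hand side is at most $\|u\|/2$. This $\ell$ is admissible when $\sigma$ is small. The functions $v=\chi_\ell u$ then form a space of the same dimension, on which $\|h\nabla v\|\leq C\|v\|$. They are supported in $(-2\ell,2\ell)\times\Gamma$, where the metric is comparable to the product metric. By the min-max principle and separation of variables, the dimension is at most $C(\ell/h)h^{1-n}$. This is (T2).

\emph{Step 3: localisation in $y$.} From now on $\ell=h^{1/3}$. Choose cut-offs $\zeta_0,\dots,\zeta_{13}$, fixed smooth functions of $y/\ell$, which vanish for $|y|\leq\ell$ and equal $1$ outside $|y|<2\ell$. We arrange that $\zeta_{k+1}=1$ near the support of $\zeta_k$. By (\ref{away}),
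\[
\|\zeta_ku\|_2\leq Ch^{-1/3}\|Pu\|+Ch^{1/3}\|\zeta_{k+1}u\|_1 .
\]
Iterating and using (\ref{ell}), we get $\|\zeta_ku\|_2\leq Ch^{-1/3}\|Pu\|+Ch^4\|u\|$ for $k=0,1$. The function $v=(1-\zeta_0)u$ therefore satisfies
\[
\|Pv\|\leq C\|Pu\|+Ch^{2/3}\|\zeta_1u\|_1\leq C\|Pu\|+Ch^4\|u\| .
\]
So it is enough to prove $\|v\|\leq Ch^{-2-\alpha}\|Pv\|$ for $v\in\cD$ supported in $|y|\leq2\ell$. All functions in the rest of the proof have this support.

\emph{Step 4: Taylor expansion.} In the collar the volume form is $\kappa(y,x')\,\rmd y\,\rmd x'$, where $\rmd x'$ is the volume form of $\Gamma$. Conjugation by $\kappa^{1/2}$ is unitary, and it turns $P$ into $-h^2\partial_y^2+h^2B(y)+W$. Here $B(y)$ is a smooth family of second order differential operators on $\Gamma$, which are symmetric and have real coefficients. Let $B_j$ be its Taylor coefficients at $y=0$. Define $P_0:=-h^2\partial_y^2+Q(y)$, where
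\[
Q(\pm t):=\sum_{j=0}^9(\pm t)^jh^2B_j+\sum_{\gamma\in\cE}a^\pm_\gamma t^\gamma,\qquad t\geq0 .
\]
By (C1), $\|(P-P_0)v\|\leq Ch^{10/3}\|v\|_2$. Thus (\ref{ell}) holds for $P_0$ as well. Since $10/3>2+\alpha$, it remains to prove that
\begin{equation}\label{goal}
\|v\|\leq Ch^{-2-\alpha}\|P_0v\| .
\end{equation}

\emph{Step 5: removal of high tangential frequencies.} Put $A_\Gamma:=-h^2\Delta_\Gamma$. (For $n=1$ it is zero, and this step is empty.) If $v$ takes values in the spectral subspace $A_\Gamma\geq M$, then
\[
M\|v\|\leq\|A_\Gamma v\|\leq C\|v\|_2\leq C(\|P_0v\|+\|v\|).
\]
Fix $M$ so large that this implies $\|v\|_2\leq C\|P_0v\|$ for such $v$. Choose smooth functions $\beta_0,\dots,\beta_4$ on $\R$, equal to $0$ on $(-\infty,M]$ and to $1$ on $[2M,\infty)$, with $\beta_{k+1}=1$ near the support of $\beta_k$. The $\beta_k(A_\Gamma)$ are semi-classical pseudodifferential operators on the closed manifold $\Gamma$ \cite[Chapter 14]{Zw2}. They commute with $\partial_y$ and preserve supports in $y$. The symbol calculus gives, uniformly in $y$,
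\[
[Q(y),\beta_k(A_\Gamma)]=S_k(y)\beta_{k+1}(A_\Gamma)+O(h^\infty),\qquad \|S_k(y)\|=O(h),
\]
as operators on $L^2(\Gamma)$. So for general $v$,
\[
\|\beta_k(A_\Gamma)v\|_2\leq C\|P_0v\|+Ch\|\beta_{k+1}(A_\Gamma)v\|+Ch^4\|v\| .
\]
Let $\Pi$ be the spectral projection of $A_\Gamma$ for $[0,2M]$. Since $1-\Pi=(1-\Pi)\beta_0(A_\Gamma)$, iteration yields
\begin{equation}\label{high}
\|(1+A_\Gamma)(1-\Pi)v\|\leq C\|P_0v\|+Ch^4\|v\| .
\end{equation}
Put $w:=\Pi v$ and $f:=-h^2w''+\Pi Q\Pi w$. Then $f=\Pi P_0v-\Pi Q(1-\Pi)v$, and so
\begin{equation}\label{rhs}
\|f\|\leq C\|P_0v\|+Ch^4\|v\| .
\end{equation}

\emph{Step 6: matching at $\Gamma$.} The range $\cH$ of $\Pi$ is finite-dimensional and is invariant under complex conjugation. Define $w_+(t):=w(t)$ and $w_-(t):=\overline{w(-t)}$ for $t\geq0$, and define $f_\pm$ in the same way. Then $-h^2w_\pm''+q_\pm w_\pm=f_\pm$, where
\[
q_\pm(z):=\Pi\Bigl(\sum_{j=0}^9(\pm z)^jh^2B_j+W_\pm(z)\Bigr)\Pi .
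\]
The operators $\Pi h^2B_j\Pi$ are self-adjoint and uniformly bounded. Their contribution to $\Im q_\pm(t\rme^{-i\phi})$ is therefore $O(\phi t)$. By Lemma \ref{sign},
\[
\Im q_\pm(t\rme^{-i\phi})\geq c(t+\phi t^\alpha)-C\phi t .
\]
Because $\alpha<1$, hypothesis (\ref{hyp}) holds once $r$ is small, independently of $h$. We apply Lemma \ref{half}(b) to $w_+$ and $w_-$, and add the results. The left-hand sides cancel, since $w$ is continuously differentiable at $0$. This leaves
\[
|w(0)|\leq Ch^{-3/2-\alpha}\|f\| .
\]
Part (a) now gives $\|w\|\leq Ch^{-2-\alpha}\|f\|$. With (\ref{high}) and (\ref{rhs}) we obtain $\|v\|\leq Ch^{-2-\alpha}\|P_0v\|+Ch^{2-\alpha}\|v\|$, and (\ref{goal}) follows. \qed

The main theorem is now immediate.

\begin{theorem}\label{main}
Let $V\in C(X)$. Let ${\cal T}$ be the set of $t\in\R$ for which $\{\Im V=t\}$ is either empty, or a hypersurface along which $V-it$ has a cusp. If $\Im\lambda\in{\cal T}$, then
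\[
\|(-h^2\Delta+V-\lambda)^{-1}\|=O(h^{-2-\alpha})\qquad\mbox{as }h\to0 .
\]
If ${\cal T}$ is dense in $\R$, then $-h^2\Delta+V+K_h$ obeys Weyl's law for every family of operators with $\|K_h\|\leq h^3$.
\end{theorem}
\Proof Adding a real constant does not affect (C1)--(C3). So $V-\lambda$ is tame whenever $\Im\lambda\in{\cal T}$, by Proposition \ref{barrier}. Now apply Proposition \ref{reduce} with $\rho=1$. \qed

To treat the operator (\ref{op}) we need the local form of the function $g$ in (\ref{g}).

\begin{lemma}\label{glem}
For each rational $t_0$ there are real polynomials $p_1,p_2$, with $p_2(0)>0$, such that
\[
g(t_0+s)=p_1(s)+|s|^\alpha p_2(s)+O(|s|^{10})\qquad\mbox{as }s\to0 .
\]
\end{lemma}
\Proof Only finitely many different functions $u\mapsto|\sin\pi(kt_0+u)|^\alpha$ occur as $k$ varies. If $kt_0\notin\Z$, the function is smooth near $u=0$. If $kt_0\in\Z$, it is $|u|^\alpha$ times a function which is smooth near $0$ and equals $\pi^\alpha$ there. In each case replace the smooth factor by its Taylor polynomial of degree $9$. Since the functions are bounded, the error is at most $C|u|^{10}$ for all real $u$. Put $u=ks$ and sum with the weights $2^{-k}$. This gives the expansion, with $p_2(0)=\pi^\alpha\sum_{kt_0\in\Z}2^{-k}k^\alpha$. \qed

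\begin{corollary}\label{explicit}
Let $V\in C^\infty(X)$, with $\Im V$ locally constant on $\partial X$. Let $\delta>0$ and $\|K_h\|\leq h^3$. Then $-h^2\Delta+V_\delta+K_h$ obeys Weyl's law for each of the potentials
\begin{itemize}
\item[\rm(a)] $V_\delta=V-\delta g(\Im V)$,
\item[\rm(b)] $V_\delta=\Re V+i\Theta(\Im V)$, where
\[
\Theta(t):=t+\delta\sum_{k=1}^\infty2^{-k}\sum_{|j|\leq k^2}\sgn(t-j/k)\,|t-j/k|^\alpha .
\]
\end{itemize}
\end{corollary}
The condition on $\partial X$ is automatic for a closed manifold or an interval. Part (b) shows that the perturbation can be taken purely imaginary, as in Redparth's example.

\medskip
\Proof Let $t_0$ be a rational regular value of $\Im V$ which is not attained on $\partial X$. The critical values and boundary values form a compact set of measure zero, by Sard's theorem, so such $t_0$ are dense. If $\Gamma=\{\Im V=t_0\}$ is not empty, orient it by $\nabla\Im V$. Then $\Im V-t_0=y\,m(y,x')$ near $\Gamma$, with $m$ smooth and positive.

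In case (a), Lemma \ref{glem} shows that $V_\delta-it_0$ satisfies (C1), with
\[
a^\pm_\alpha=-\delta p_2(0)\,m(0,x')^\alpha<0 .
\]
This gives (C3), and (C2) is clear. So $t_0\in{\cal T}$, and Theorem \ref{main} applies.

In case (b), $\Theta$ is an increasing homeomorphism of $\R$, and $\Theta(t)-t$ is increasing. For $a\neq0$, scaling shows that $s\mapsto\sgn(a+s)|a+s|^\alpha$ differs from its Taylor polynomial of degree $9$ by at most $C|a|^{\alpha-10}|s|^{10}$. If $a=t_0-j/k\neq0$, then $c/k\leq|a|\leq Ck$. We may therefore sum the expansions, obtaining
\[
\Theta(t_0+s)=p_3(s)+b\sgn(s)|s|^\alpha+O(|s|^{10})
\]
with $p_3$ a real polynomial and $b>0$. Hence $V_\delta-i\Theta(t_0)$ has a cusp along $\Gamma$, with $a^\pm_\alpha=\pm ib\,m(0,x')^\alpha$. The numbers $\Theta(t_0)$ are dense, so Theorem \ref{main} applies again. \qed

As $\delta\to0$, the Weyl measure of $V_\delta$ tends to that of $V$. For $V(x)=ix$ on $(-1,1)$, letting first $h\to0$ and then $\delta\to0$ thus gives the density $(\Re\lambda)^{-1/2}$ on the whole half-strip $\Re\lambda>0$, $|\Im\lambda|<1$. In the opposite order the eigenvalues concentrate on the Y of \cite{Shk}. The same example shows that (b) is false for $\alpha=1$, since $\Theta$ is then linear.

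\begin{remark}
The perturbation in (a) does not remove the pseudospectrum. For almost every $t$ we have ${\rm dist}(kt,\Z)\geq ck^{-2}$ for all $k$. Expanding (\ref{g}) term by term then shows that $g$ agrees with a smooth function to infinite order at $t$. If $t$ is also a regular value of $\Im V$, the Gaussian quasimodes of \cite{Dav,Zw1} can still be used. They show that the resolvent exceeds every power of $h^{-1}$ at each point $V_\delta(x)+E$ with $\Im V(x)=t$ and $E>0$. Lines of polynomial growth and lines of faster growth are thus densely interlaced.
\end{remark}

\section{Large eigenvalues for a complex weight}\label{s:weight}

Let $\rho\in C^\infty(X)$ be complex and nowhere zero, and consider $-\Delta u=\lambda\rho u$. Agmon's theorem \cite{Agm} gives completeness of the root vectors when the values of $\rho$ lie in an angle smaller than $2\pi/n$. Without some condition the spectrum need not even be discrete. For instance, if $\rho=\rme^{ix}$ on the circle, then $\sum_{k\geq0}\lambda^k\rme^{ikx}/(k!)^2$ is an eigenfunction for every $\lambda\in\C$ (compare \cite{See}). We show that an arbitrarily small explicit change in $|\rho|$ always removes these difficulties. Since $g$ has period $1$, we may define
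\[
\rho_\delta:=\rho\,\Bigl(1+\delta g\Bigl(\frac{\arg\rho}{2\pi}\Bigr)\Bigr),\qquad
\cL:=-\rho_\delta^{-1}\Delta\quad\mbox{on }\cD .
\]

\begin{theorem}\label{weight}
Let $\delta>0$, and suppose that $\rho/|\rho|$ is locally constant on $\partial X$. Then $\cL$ has discrete spectrum, and its root vectors span a dense subspace of $L^2(X)$. If $I$ is an arc such that $\{x:-\arg\rho(x)\in\partial I\}$ has measure zero, the number of eigenvalues with $|\lambda|\leq R$ and $\arg\lambda\in I$ is
\[
\frac{\omega_n}{(2\pi)^n}\,R^{n/2}\int_{\{-\arg\rho\in I\}}|\rho_\delta|^{n/2}\,\rmd x+o(R^{n/2})
\]
as $R\to\infty$. Here $\omega_n$ is the volume of the unit ball in $\R^n$.
\end{theorem}
\Proof Call $\theta$ admissible if $\theta/2\pi$ is rational and $\rme^{-i\theta}$ is a regular value of $\rho/|\rho|$ which is not attained on $\partial X$. Admissible angles are dense, by Sard's theorem. Let $\lambda=|\lambda|\rme^{i\theta}\neq0$ with $\theta$ admissible, and put $W=-\lambda\rho_\delta$. Then $W\in(-\infty,0]$ exactly on $\Gamma=\{\rho/|\rho|=\rme^{-i\theta}\}$. Near $\Gamma$ write $\arg\rho=-\theta-2\pi s$. With a suitable orientation, $s=y\,m(y,x')$ with $m$ smooth and positive, and
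\[
W=-|\lambda\rho|\,\rme^{-2\pi is}\bigl(1+\delta g(-\theta/2\pi-s)\bigr).
\]
So (C2) holds, and Lemma \ref{glem} gives (C1) with $a^\pm_\alpha<0$. By Proposition \ref{barrier}, $W$ is tame.

Applying (T1) to $W=-\rme^{i\theta}\rho_\delta$ with $h=|\lambda|^{-1/2}$, we find that
\begin{equation}\label{ray}
\|(\cL-\lambda)^{-1}\|=O(|\lambda|^{\alpha/2})
\end{equation}
as $\lambda\to\infty$ along any admissible ray. In particular the resolvent exists somewhere. It is compact, so the spectrum is discrete. By Proposition \ref{reduce} with $V=0$, the operator $h^2\cL$ obeys Weyl's law. Taking $h=R^{-1/2}$ gives the counting formula.

For completeness, fix $\lambda_0\notin\Spec(\cL)$ and put $S=(\cL-\lambda_0)^{-1}$. This operator maps $L^2$ into $H^2$, so it belongs to the Schatten class of any integer order $k>n/2$. Let $d(z):=\det_k(1-zS)$ be the regularised determinant. By Carleman's inequality \cite[XI.9]{DS}, both $d(z)$ and $d(z)(1-zS)^{-1}$ are entire functions of finite order.

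Let $v$ be orthogonal to all root vectors, and let $u\in L^2(X)$. The function $E(\lambda):=\langle(\cL-\lambda)^{-1}u,v\rangle$ is entire, because the principal parts of the resolvent take values in the root subspaces. Since $(\cL-\lambda)^{-1}=S(1-(\lambda-\lambda_0)S)^{-1}$, the function $E$ is a quotient of entire functions of finite order, and so has finite order itself. The admissible rays divide the plane into sectors as narrow as we please. By (\ref{ray}) and the Phragm\'en--Lindel\"of theorem, $E(\lambda)=O(|\lambda|^{\alpha/2})$ at infinity, so $E$ is constant. Thus $\langle S^2u,v\rangle=E'(\lambda_0)=0$ for all $u$. The range of $S^2$ is dense, and therefore $v=0$. \qed

\end{document}
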